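\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage{hyperref}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\oH}{\operatorname{H}}
\newcommand{\spec}{\operatorname{Spec}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\Gm}{\mathbb{G}_{\rm m}}
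\newcommand{\bmu}{\bm{\mu}}

\newtheorem{Teo}{Theorem}[section]
\newtheorem{Lemma}[Teo]{Lemma}
\newtheorem{Cor}[Teo]{Corollary}
\newtheorem{Prop}[Teo]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Teo]{Definition}
\newtheorem{Notation}[Teo]{Notation}
\newtheorem{Remark}[Teo]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Undecidability and quotient stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that no algorithm decides whether a proper Deligne--Mumford stack is a quotient stack. More precisely, for every recursively enumerable set $S$ of primes we construct a normal proper fivefold, and an integral cohomology class on it, whose associated $\bmu_p$-gerbe is a quotient stack exactly when $p\in S$.
\end{abstract}
\maketitle

\section{Introduction}

An algebraic stack is easiest to handle when it has the form $[V/\GL_N]$ for an algebraic space $V$, since its geometry is then the equivariant geometry of $V$. Such presentations often exist locally \cite{AHR}, and it is a basic problem to recognize the stacks which have one globally.

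Several partial answers are known. A smooth Deligne--Mumford stack is a quotient stack if its generic stabilizer is trivial \cite{EHKV} or, in characteristic $0$, if it is separated with quasi-projective coarse space \cite{KV,dJ}. Among stacks with affine stabilizers, the quotients of quasi-affine schemes are characterized by the resolution property \cite{Tot,Gro}. Di Lorenzo and Inchiostro \cite{DLI} found a valuative criterion which detects torus quotients of separated Deligne--Mumford stacks, among smooth stacks with a separated good moduli space. They turn to this variant after observing that it is unclear whether a complete criterion for quotient stacks exists at all.

In this paper we show that there is no complete criterion which can be checked by an algorithm, even for normal proper Deligne--Mumford stacks with a fixed coarse space. Recall that a set of integers is \emph{recursively enumerable} if some algorithm lists its elements. A class $\beta\in\oH^2(X(\bC),\bZ)$ reduces to a class $\beta_n\in\oH^2(X,\bmu_n)$, so it defines a $\bmu_n$-gerbe $\cX_n\to X$ for each $n$.

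\begin{Teo}\label{teo main}
Let $S$ be a recursively enumerable set of primes. There are a normal proper variety $X$ of dimension five over $\overline{\bQ}$ and a class $\beta\in\oH^2(X(\bC),\bZ)$ such that, for every prime $p$,
\[
\cX_p\text{ is a quotient stack}\quad\Longleftrightarrow\quad p\in S.
\]
Instead of a normal fivefold, one can take for $X$ a normal proper rational variety with isolated singularities, or a reduced proper scheme of dimension three.
\end{Teo}

Dimension three is optimal, as every $\bmu_n$-gerbe over a separated surface is a quotient stack \cite{Mat}. Choosing $S$ not recursive gives the following.

\begin{Cor}\label{cor main}
Over $\overline{\bQ}$, there is no algorithm for any of the following problems:
\begin{enumerate}
\item deciding whether a normal proper Deligne--Mumford stack of dimension five is a quotient stack;
\item deciding whether a class in the cohomological Brauer group $\Br'(X)$ lies in the Azumaya Brauer group $\Br(X)$, for a suitable fixed normal proper fivefold $X$;
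\item deciding whether a stack with affine diagonal and a proper good moduli space is the quotient of a Deligne--Mumford stack by some $\GL_N$.
\end{enumerate}
In each case, no algorithm can even list the instances with a negative answer.
\end{Cor}

Thus no collection of finitely verifiable obstructions, which an algorithm can enumerate, accounts for all the stacks that are not quotients. Problem (3) is the variant proposed in \cite{DLI}, without the restrictions to tori and to smooth stacks.

The link between gerbes and Grothendieck's question on the equality $\Br=\Br'$ is due to \cite{EHKV}, where one also finds a non-separated Deligne--Mumford stack which is not a quotient stack. The recent account \cite[\S\S1--2]{GHM} lists the existence of separated examples as open. Any prime outside $S$ gives one. The content of Theorem~\ref{teo main} is that, on a single variety, positive and negative answers can alternate in any recursively enumerable pattern.

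The reason is that the question of being a quotient stack can encode arbitrary equations in invertible matrices. Set $\zeta_n=e^{2\pi i/n}$.

\begin{Teo}[Theorems~\ref{teo normal} and~\ref{teo threefold}]\label{teo universal}
Let $\omega_1,\dots,\omega_m$ be words in $x_1^{\pm1},\dots,x_g^{\pm1}$, and let $w_1,\dots,w_m$ be integers. There are a scheme $X$, of any of the three kinds in Theorem~\ref{teo main}, and a class $\beta\in\oH^2(X(\bC),\bZ)$ with the following property. For every $n$, the gerbe $\cX_n$ is a quotient stack if and only if the system
\begin{equation}\label{eq system}
\omega_i(x_1,\dots,x_g)=\zeta_n^{w_i}\Id,\qquad i=1,\dots,m,
\end{equation}
has a solution in $\GL_r(\bC)$ for some $r\ge1$.
\end{Teo}

Roughly, the construction goes as follows. The words $\omega_i$ define a two-dimensional complex, and hence a union of coordinate planes in a projective space. A twisted vector bundle which is trivial on each plane gives a solution of \eqref{eq system}. To force this triviality, we attach to every plane a Calabi--Yau threefold with many rigid lines. We then map the whole configuration to a variety $X$ in which these lines are contracted and certain surfaces are homologous to zero. The Bogomolov inequality shows that every twisted bundle on $X$ is trivial on the planes.

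Conversely, a solution of \eqref{eq system} gives a twisted bundle only on the configuration, whereas we need one on $X$. In the normal case this is provided by an extension of Gabber's theorem \cite{dJ} to certain non-projective schemes.

\begin{Teo}[Theorem~\ref{teo gabber}]
Let $X\to Y$ be a proper morphism to a projective scheme over $\overline{\bQ}$, which is an isomorphism over the complement of a finite set $\Sigma$ of closed points. A $\bmu_n$-gerbe over $X$ is a quotient stack if, for every $s\in\Sigma$, it becomes trivial on a finite \'etale cover of the fiber $X_s$.
\end{Teo}

Several ideas come from earlier work. The simulation of machines in finite quotients of groups goes back to Slobodskoi \cite{Slob}; see also \cite{KMS,BW}. Slofstra \cite{Slof} proved that it is undecidable whether a central involution survives in a finite-dimensional representation. Encoding groups by unions of planes, and realizing reducible varieties as exceptional loci, are ideas of Simpson \cite{Sim11} and Kapovich--Koll\'ar \cite{KK}. The numerical fact we exploit, that the number of rigid lines on a threefold can exceed its degree, also underlies Oguiso's Moishezon threefolds \cite{Ogu}.

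Section~\ref{sec linear} encodes a recursively enumerable set in a system \eqref{eq system}. In Section~\ref{sec not quotient} we extract a solution of the system from a quotient presentation, and in Section~\ref{sec gabber} we extend Gabber's theorem. Section~\ref{sec construction} contains the construction of $X$ and the proofs of the main results.

\subsection{Conventions}
Unless we specify otherwise, schemes and stacks are of finite type over $k=\overline{\bQ}\subset\bC$. Varieties are integral and separated, covers are surjective, and DM stands for Deligne--Mumford. The homology and cohomology of $X$ with constant coefficients are those of $X(\bC)$. For finite coefficients we identify the latter with \'etale cohomology, and we identify finite \'etale covers with finite covering spaces. For an integral class $\beta$, we write $\beta_n$ for its image under $\bZ\to\bmu_n$, $1\mapsto\zeta_n$.

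A stack is a quotient stack if and only if it has a vector bundle on whose fibers the stabilizers act faithfully \cite[Lemma 2.12]{EHKV}. For $\alpha\in\oH^2(X,\bmu_n)$, an \emph{$\alpha$-twisted bundle} is a vector bundle of everywhere positive rank on the gerbe of $\alpha$, on which $\bmu_n$ acts by its standard character. We call $\alpha$ \emph{Azumaya} if such a bundle exists. This is equivalent to the image of $\alpha$ in $\oH^2(X,\Gm)$ lying in $\Br(X)$, and to the gerbe being a quotient stack \cite[Theorem 3.6]{EHKV}.

Azumaya classes are stable under pull-back. A class which becomes Azumaya on a finite flat cover is Azumaya, by push-forward. Gabber's theorem \cite{dJ} says that on a projective scheme every class is Azumaya.

\section{Linear classes}\label{sec linear}

In this section we attach a cohomology class to the system \eqref{eq system}, and we show that such systems can simulate any computation.

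\subsection{Weighted presentations}
Let $1\to\bmu_n\to\widetilde G\to G\to1$ be a central extension of discrete groups. A principal $G$-cover $\tau$ has an obstruction class $\partial\tau\in\oH^2(-,\bmu_n)$. This class is compatible with pull-back, so it vanishes on the total space of $\tau$.

\begin{Def}
Let $K$ be a finite connected cell complex. A class $c\in\oH^2(K,\bmu_n)$ is \emph{linear} if $c=\partial\tau$ for some $\tau$, where $\widetilde G=\GL_r(\bC)$ for some $r\ge1$, with the discrete topology and with $\bmu_n$ embedded as scalars.
\end{Def}

\begin{Lemma}\label{lemma malcev}
If $c$ is linear, then $c=\partial\tau$ for a central extension in which $\widetilde G$ is finite.
\end{Lemma}

\begin{proof}
Replace $\GL_r(\bC)$ by the preimage of the monodromy group, which is finitely generated. Finitely generated linear groups are residually finite by Malcev's theorem \cite{Mal}. So this preimage has a finite quotient into which $\bmu_n$ injects, and we take the induced cover.
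\end{proof}

Suppose that $K$ is a simplicial complex with ordered vertices, and represent $c$ by a cocycle $(c_{uvt})$. Then $c$ is linear if and only if there are invertible matrices $g_{uv}$ of the same size, one for each edge $u<v$, such that
\begin{equation}\label{eq cocycle}
g_{uv}\,g_{vt}=c_{uvt}\,g_{ut}\qquad\text{for every triangle }u<v<t.
\end{equation}
The sign convention for $\partial$ plays no role, since passing to duals exchanges $c$ and $c^{-1}$.

\begin{Def}
A \emph{weighted presentation} consists of generators $x_1,\dots,x_g$, words $\omega_1,\dots,\omega_m$ and integers $w_1,\dots,w_m$. It is \emph{$n$-solvable} if \eqref{eq system} has a solution in some $\GL_r(\bC)$ with $r\ge 1$.
\end{Def}

We may assume that $m\geq1$ and that the words are nonempty, as they need not be reduced. Let $K$ be the complex with one vertex, a loop for each $x_j$, and a $2$-cell for each $\omega_i$. The integers $w_i$ define a class $w\in\oH^2(K,\bZ)$. We write $[w]_n$ for its image in $\oH^2(K,\bmu_n)$.

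A homomorphism $\pi_1(K)\to\GL_r(\bC)/\bmu_n$ is given by matrices on which each $\omega_i$ takes a value in $\bmu_n$. These values form a cellular cocycle representing the obstruction class. Rescaling the matrices by elements of $\bmu_n$ changes it by an arbitrary coboundary. Therefore
\begin{equation}\label{eq solvable}
\text{the presentation is $n$-solvable}\quad\Longleftrightarrow\quad [w]_n\text{ is linear}.
\end{equation}

\subsection{Counter machines}
The goal of this subsection is the following.

\begin{Teo}\label{teo presentation}
For every recursively enumerable set $S$ of primes, there is a weighted presentation which is $p$-solvable, for $p$ prime, if and only if $p\in S$.
\end{Teo}

We begin with the analogous statement for associative unital rings.

\begin{Lemma}\label{lemma ring}
There are a finitely presented ring $\Lambda$ and an element $e\in\Lambda$ such that, for every prime $p$:
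\begin{enumerate}
\item if $p\in S$, then $e$ has additive order $p$ in some finite quotient of $\Lambda$;
\item if $p$ divides the additive order of $e$ in some finite quotient of $\Lambda$, then $p\in S$.
\end{enumerate}
\end{Lemma}

\begin{proof}
A counter machine has counters $a_1,\dots,a_l\in\bZ_{\ge0}$ and finitely many states. One state is the halting state. Every other state $s$ carries one instruction, of one of two kinds:
\begin{itemize}
\item $\mathrm{Inc}(i;s')$: increase $a_i$ by one and go to $s'$;
\item $\mathrm{Dec}(i;s',s'')$: if $a_i>0$, decrease it by one and go to $s'$; otherwise go to $s''$.
\end{itemize}
There is a machine which, started in its initial state $s_2$ with counters $(p,0,\dots,0)$, halts if and only if $p\in S$; see \cite{Min} or \cite[\S2.3]{KMS}. We add a counter which is increased after every step. Then some counter is unbounded along any infinite run.

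We add two more states, whose purpose is to load the input. The state $s_0$ carries $\mathrm{Inc}(1;s_1)$. From $s_1$ one goes to $s_2$ if $p$ divides $a_1$, and to $s_0$ otherwise. We call \emph{$p$-run} the run which starts at $s_0$ with all counters zero. It is finite if and only if $p\in S$.

The ring $\Lambda$, which does not depend on $p$, has generators $e,h,h'$, generators $u_i,d_i$ for each counter, and a generator $\pi_s$ for each state. Its relations are:
\begin{itemize}
\item[(a)] $u_i$ and $d_i$ commute with $u_j$ and $d_j$ for $i\ne j$;
\item[(b)] $d_ie=0$, \ $he=0$, \ $\pi_{s_0}e=e$, \ $hu_1=u_1(h+1)$;
\item[(c)] $d_iu_i\pi_s=\pi_s$ and $(1-\pi_{s'})u_i\pi_s=0$, if $s$ carries $\mathrm{Inc}(i;s')$;
\item[(d)] $(1-\pi_{s'})d_i\pi_s=0$ and $(1-\pi_{s''})(1-u_id_i)\pi_s=0$, if $s$ carries $\mathrm{Dec}(i;s',s'')$;
\item[(e)] $(1-\pi_{s_0})h\pi_{s_1}=0$ and $(1-\pi_{s_2})(1-h'h)\pi_{s_1}=0$.
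\end{itemize}

\underline{Proof of (1).} Choose $M$ larger than all the counter values in the $p$-run. Consider the $\bF_p$-vector space with basis $\{0,\dots,M\}^l$. Let $u_i$ and $d_i$ raise and lower the $i$-th coordinate of a basis vector, giving $0$ if the result leaves the box. Let $h$ multiply the basis vector $a$ by $a_1$. Let $h'$ multiply it by $a_1^{-1}$ if $p\nmid a_1$, and by $0$ otherwise. Finally, let $e$ be the coordinate projection onto the origin, and $\pi_s$ the coordinate projection onto the span of those $a$ for which $(s,a)$ occurs in the $p$-run.

The operator $1-u_id_i$ is the projection onto $\{a_i=0\}$, and $1-h'h$ is the projection onto $\{p\mid a_1\}$. So (a)--(e) hold, and $e$ has order $p$ in the image of $\Lambda$.

\underline{Proof of (2).} In the given finite ring, let $v$ be an integer multiple of $e$ of additive order $p$. Put $v(a)=u_1^{a_1}\cdots u_l^{a_l}v$. We claim that for each configuration $(s,a)$ of the $p$-run
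\begin{equation}\label{eq run}
\pi_sv(a)=v(a),\qquad d_iu_i^tv=u_i^{t-1}v\quad\text{for all $i$ and }1\le t\le a_i .
\end{equation}
This holds at the start by (b). We assume it for $(s,a)$ and prove it for the next configuration.

If $s$ carries $\mathrm{Inc}(i;s')$, then (c) gives $\pi_{s'}u_iv(a)=u_iv(a)$ and $d_iu_iv(a)=v(a)$. Multiply the last equality by $\prod_{j\neq i}d_j^{a_j}$. Using (a) and $d_j^{a_j}u_j^{a_j}v=v$, we get $d_iu_i^{a_i+1}v=u_i^{a_i}v$, as needed.

If $s$ carries $\mathrm{Dec}(i;s',s'')$, then $d_iv(a)=v(a_1,\dots,a_i-1,\dots,a_l)$ when $a_i>0$, and $d_iv(a)=0$ when $a_i=0$. The two relations in (d) settle these two cases.

If $s=s_1$, then $a=(a_1,0,\dots,0)$, and $hv(a)=a_1v(a)$ by (b). Since $pv(a)=0$, the two relations in (e) settle the cases $p\nmid a_1$ and $p\mid a_1$. This proves the claim.

If the $p$-run were infinite, some counter $a_i$ would be unbounded. By \eqref{eq run} we would have $d_i^tu_i^tv=v\ne0$ and $d_i^tu_i^{t'}v=0$ for all $t'<t$. The elements $u_i^tv$ would then be pairwise distinct, which is impossible in a finite ring.
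\end{proof}

\begin{proof}[Proof of Theorem~\ref{teo presentation}]
Let $\Gamma=\St_4(\Lambda)$ be the Steinberg group. It has generators $x_{ij}(\lambda)$ for $1\le i\ne j\le4$ and $\lambda\in\Lambda$. Its relations say that $x_{ij}$ is additive in $\lambda$, that $[x_{ij}(\lambda),x_{jl}(\lambda')]=x_{il}(\lambda\lambda')$ for $i\neq l$, and that $x_{ij}$ commutes with $x_{i'j'}$ when $j\ne i'$ and $i\ne j'$. Since $\Lambda$ is finitely presented, so is $\Gamma$, by \cite[Theorem 3]{KM}. Put $x=x_{12}(e)$.

Take a finite presentation of $\Gamma$, and give weight $0$ to its relators. Add a generator $y$, and the word $xyx^{-1}y^{-1}$ with weight $1$.

If $p\in S$, then $x$ has order $p$ in the finite group $\GL_4(\overline\Lambda)$, where $\overline\Lambda$ is given by Lemma~\ref{lemma ring}(1). In the regular representation of this group, all $p$-th roots of unity occur as eigenvalues of $x$ with the same multiplicity. So there is a matrix $y$ with $yxy^{-1}=\zeta_p^{-1}x$, and the presentation is $p$-solvable.

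Conversely, consider a solution. By Malcev's theorem, the group it generates has a finite quotient in which $\zeta_p\Id$ is nontrivial. There $x$ is conjugate to $\zeta_p^{-1}x$, so its order is divisible by $p$. Let $I$ be the set of $\lambda\in\Lambda$ such that $x_{12}(\lambda)$ dies in this quotient. It is an additive subgroup of finite index. It is a two-sided ideal, because
\begin{align*}
x_{12}(\lambda\lambda')&=[[x_{12}(\lambda),x_{23}(\lambda')],x_{32}(1)],\\
x_{12}(\lambda'\lambda)&=[x_{13}(1),[x_{31}(\lambda'),x_{12}(\lambda)]].
\end{align*}
The order of the image of $x$ is the additive order of $e$ in $\Lambda/I$. Hence $p\in S$ by Lemma~\ref{lemma ring}(2).
\end{proof}

\section{When a gerbe is not a quotient stack}\label{sec not quotient}

In this section we construct a projective scheme $Z$ from a weighted presentation. We then find conditions on a morphism $Z\to X$ which force Azumaya classes on $X$ to be linear.

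\subsection{A threefold with many lines}
Let $P\subset(\bP^1)^4$ be a general hypersurface of multidegree $(2,2,2,2)$. By the Lefschetz theorems, $P$ is simply connected and $\Pic(P)$ is freely generated by the four hyperplane classes $H_i$. For $H=\sum H_i$ we have $H_i\cdot H^2=12$ and $H^3=48$.

In the coordinates of the $i$-th factor, the equation of $P$ is $F_0z_0^2+F_1z_0z_1+F_2z_1^2$, where the $F_j$ are general forms of multidegree $(2,2,2)$. These have $48$ transversal common zeros. So the projection $P\to(\bP^1)^3$ has $48$ fibers isomorphic to $\bP^1$, and its other fibers are finite. We call the former the \emph{lines of direction $i$}.

A line $C$ has $H\cdot C=1$. Its normal bundle is the kernel of $(z_0^2,z_0z_1,z_1^2)\colon\cO^{\oplus3}\to\cO(2)$, namely $\cO(-1)^{\oplus2}$. The $192$ lines are pairwise disjoint: pairs of coordinate lines through a point of $(\bP^1)^4$ depend on four parameters, and containing such a pair imposes five conditions on $P$.

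We fix a line $\ell=\{o\}\times\bP^1$ of direction $4$, and a smooth surface $\Theta\in|H|$ which contains none of the lines.

We will use two standard results on smooth complex projective varieties.
\begin{itemize}
\item[(B)] Let $D$ be a nef and big divisor on a threefold, and let $G$ be a torsion-free sheaf which is slope semistable for $D$. Then $2\rk(G)\ch_2(G)\cdot D\le c_1(G)^2\cdot D$. This form of the Bogomolov inequality is \cite[Theorem 3.2]{Lan}.
\item[(S)] Let $D$ be ample on a simply connected variety of dimension $d\geq 2$. A slope semistable vector bundle with $c_1=0$ and $\ch_2\cdot D^{d-2}=0$ is trivial. Indeed, it is an extension of stable bundles with vanishing Chern classes \cite[Theorem 2]{Sim92}, these come from unitary representations of the fundamental group \cite{MR}, and $\oH^1(\cO)=0$.
\end{itemize}

\begin{Prop}\label{prop rigid}
Let $E$ be a vector bundle on $P_\bC$ which is trivial on all the lines, except possibly $\ell$. Then $c_1(E)=0$. If moreover $\ch_2(E)\cdot H=0$, then $E$ is trivial.
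\end{Prop}

\begin{proof}
A line bundle on $P$ is determined by its degrees on four lines of different directions, so $c_1(E)=0$. By (S), it remains to show that $E$ is semistable for $H$ when $\ch_2(E)\cdot H=0$.

Choose a set $\cL$ of $188$ lines, $47$ in each direction, which does not contain $\ell$. For every divisor class $\xi$ we have
\begin{equation}\label{eq average}
\frac1{188}\sum_{C\in\cL}\xi\cdot C=\frac{\xi\cdot H^2}{48},
\end{equation}
as one checks on the $H_i$.

Suppose that the Harder--Narasimhan filtration $0=E_0\subset\dots\subset E_t=E$ has $t\ge2$. Put
\[
r_i=\rk(E_i/E_{i-1}),\quad \xi_i=c_1(E_i),\quad a_i=\frac{\xi_i\cdot H^2}{48},\quad \lambda_i=\frac{a_i-a_{i-1}}{r_i}.
\]
Then $a_0=a_t=0$ and $\lambda_1>\dots>\lambda_t$.

For $C\in\cL$, let $m_{i,C}$ be the order of vanishing along $C$ of the map $\det E_i\to\bigwedge^{\rk E_i}E$. Its leading term is a nonzero map
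\[
(\det E_i)|_C\longrightarrow \Big(\bigwedge\nolimits^{\rk E_i}E\Big)\Big|_C\otimes\Sym^{m_{i,C}}N_{C/P}^\vee .
\]
As $E|_C$ is trivial, the target is a sum of copies of $\cO(m_{i,C})$. Hence $m_{i,C}\ge\xi_i\cdot C$.

Let $m_i$ be the average of the $m_{i,C}$ over $\cL$, and put $\nu_i=(m_i-m_{i-1})/r_i$. We have $m_0=m_t=0$, and $m_i\ge a_i$ by \eqref{eq average}. Summation by parts gives
\[
\sum_{i=1}^t r_i\lambda_i(\nu_i-\lambda_i)=\sum_{i=1}^{t-1}(m_i-a_i)(\lambda_i-\lambda_{i+1})\ge0.
\]
Since $\nu_i^2\ge\lambda_i^2+2\lambda_i(\nu_i-\lambda_i)$, it follows that
\begin{equation}\label{eq energy}
\sum r_i\nu_i^2\ge\sum r_i\lambda_i^2>0.
\end{equation}

Let $b\colon\widetilde P\to P_\bC$ be the blow-up of the lines in $\cL$, with exceptional divisors $D_C$. Let $\widetilde E_i\subset b^*E$ be the saturated subsheaf which agrees with $E_i$ away from these divisors, and put $G_i=\widetilde E_i/\widetilde E_{i-1}$. Then $c_1(\widetilde E_i)=b^*\xi_i+\sum_Cm_{i,C}D_C$. Since $D_C\cdot(b^*H)^2=0$, slopes for $b^*H$ can be computed away from the $D_C$. So the torsion-free sheaf $G_i$ is semistable for $b^*H$.

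We have $D_C^2\cdot b^*H=-1$ and $D_C\cdot b^*\xi\cdot b^*H=0$ for all $\xi$. Therefore
\begin{align*}
c_1(G_i)^2\cdot b^*H&=(\xi_i-\xi_{i-1})^2\cdot H-\sum_{C\in\cL}(m_{i,C}-m_{i-1,C})^2\\
&\le 48\,r_i^2\lambda_i^2-188\,r_i^2\nu_i^2.
\end{align*}
Here we bounded the first term by the Hodge index theorem, and the second by the Cauchy--Schwarz inequality. Now (B) and \eqref{eq energy} give
\[
0=2\ch_2(E)\cdot H=\sum_i2\ch_2(G_i)\cdot b^*H\le\sum_ir_i(48\lambda_i^2-188\nu_i^2)<0,
\]
a contradiction.
\end{proof}

\subsection{The scheme of a presentation}
The following notation will be in force in this section and in Section~\ref{sec construction}.

\begin{Notation}\label{notation Z}
Let $K$ be the complex of a weighted presentation. We subdivide it into a simplicial complex with vertices $0,\dots,N$. We do this so that each $2$-cell has a vertex, its \emph{center}, whose closed star lies in the interior of the cell.

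A simplex $\sigma$ spans a coordinate subspace $\Pi_\sigma\subset\bP^N$. Let $T$ be the reduced union of these subspaces. For each triangle $\sigma$ choose a general line $\ell_\sigma\subset\Pi_\sigma$. These lines are pairwise disjoint and avoid the coordinate points.

Put $A=(\bP^1)^3\times\bP^N$. An isomorphism $\bP^1\cong\ell_\sigma$ identifies $P$ with a subvariety $P_\sigma\subset(\bP^1)^3\times\ell_\sigma$ of $A$. We identify $T$ with $\{o\}\times T$, and define the reduced connected scheme
\[
Z=T\cup\bigcup_\sigma P_\sigma\subset A.
\]
The threefolds $P_\sigma$ are pairwise disjoint, and $P_\sigma\cap T=\ell_\sigma$ is the copy of $\ell$.

The \emph{marked lines} are the copies of the other $191$ lines, in all the $P_\sigma$. The \emph{marked surfaces} are the planes $\Pi_\sigma$ and the copies $\Theta_\sigma\subset P_\sigma$ of $\Theta$. They are smooth and simply connected.

Finally, let $\rho\colon Z(\bC)\to K$ be the continuous map with barycentric coordinates $|z_v|^2/\sum_u|z_u|^2$, where the $z_v$ are the coordinates of $\bP^N$. It sends $\Pi_\sigma\cup P_\sigma$ into $\sigma$.
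\end{Notation}

\begin{Def}
A morphism $j\colon Z\to X$ to a proper scheme is a \emph{realization} if it contracts each marked line to a point, and $j_*[R]=0$ in $\oH_4(X,\bQ)$ for each marked surface $R$.
\end{Def}

\begin{Teo}\label{teo obstruction}
Let $j\colon Z\to X$ be a realization. Let $c\in\oH^2(K,\bmu_n)$ and $\alpha\in\oH^2(X,\bmu_n)$ satisfy $j^*\alpha=\rho^*c$. If $\alpha$ is Azumaya, then $c$ is linear.
\end{Teo}

\begin{proof}
We work over $\bC$. Let $E$ be an $\alpha$-twisted bundle. Then $E^{\otimes n}$ descends to a vector bundle $F$ on $X$.

The open set $U_v=\{z_v\ne0\}\subset Z$ is the preimage under $\rho$ of the open star of $v$. So a simplicial cocycle $(c_{uvt})$ for $c$ is also a \v Cech cocycle for $\rho^*c$, on the Zariski cover $(U_v)$. Hence $j^*E$ is given by vector bundles $E_v$ on $U_v$, of some rank $r\geq 1$, and isomorphisms $\varphi_{uv}\colon E_v\to E_u$ on the overlaps, with
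\[
\varphi_{uv}\varphi_{vt}=c_{uvt}\varphi_{ut}\qquad(u<v<t).
\]

Fix a triangle $\sigma=\{u<v<t\}$. Only $U_u$, $U_v$ and $U_t$ meet $\Pi_\sigma\cup P_\sigma$. The isomorphisms $\varphi_{uv}$, $\varphi_{vt}$ and $c_{uvt}\varphi_{ut}$ define a vector bundle $E_\sigma$ on $\Pi_\sigma\cup P_\sigma$, and $E_\sigma^{\otimes n}$ is the restriction of $j^*F$.

\underline{$E_\sigma$ is trivial on $\Pi_\sigma$.} On a marked line $E_\sigma^{\otimes n}$ is trivial. As $E_\sigma$ splits there into line bundles, it is trivial too. So $c_1(E_\sigma|_{P_\sigma})=0$ by Proposition~\ref{prop rigid}. On any marked surface $R\subset\Pi_\sigma\cup P_\sigma$ where $c_1(E_\sigma)$ vanishes, we have
\begin{equation}\label{eq ch2}
nr^{n-1}\ch_2(E_\sigma)\cdot[R]=\ch_2(F)\cdot j_*[R]=0.
\end{equation}
Taking $R=\Theta_\sigma$, Proposition~\ref{prop rigid} shows that $E_\sigma$ is trivial on $P_\sigma$, and in particular on $\ell_\sigma$. It is then trivial on a general line of $\Pi_\sigma$, so $E_\sigma|_{\Pi_\sigma}$ is semistable with $c_1=0$. We conclude by (S) and by \eqref{eq ch2} for $R=\Pi_\sigma$.

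\underline{The matrices.} Let $V_v$ be the fiber of $E_v$ at the coordinate point $\Pi_v$. For an edge $u<v$, the isomorphism $\varphi_{uv}$ defines a vector bundle on the line $\Pi_{uv}$. If the edge lies in a triangle $\sigma$, this bundle is isomorphic to the restriction of $E_\sigma$, so it is trivial. Evaluating its global sections at the two coordinate points gives an isomorphism $g_{uv}\colon V_v\to V_u$, which does not depend on $\sigma$. For the other edges we choose $g_{uv}$ arbitrarily.

Let $(e_u,e_v,e_t)$ be a global section of $E_\sigma|_{\Pi_\sigma}$. Then $(e_u,e_v)$, $(e_v,e_t)$ and $(e_u,c_{uvt}e_t)$ restrict to sections of the bundles on the three coordinate lines. So the values at the coordinate points satisfy
\[
g_{uv}g_{vt}\,e_t(\Pi_t)=e_u(\Pi_u)=c_{uvt}\,g_{ut}\,e_t(\Pi_t).
\]
The vector $e_t(\Pi_t)\in V_t$ is arbitrary, so \eqref{eq cocycle} holds.
\end{proof}

\section{From finite covers to a quotient presentation}\label{sec gabber}

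In this section we prove the existence result needed for the converse of Theorem~\ref{teo obstruction}. It is independent of the previous sections.

\begin{Teo}\label{teo gabber}
Let $f\colon X\to Y$ be a proper morphism to a projective scheme, which is an isomorphism over the complement of a finite set $\Sigma$ of closed points. Let $\alpha\in\oH^2(X,\bmu_n)$. If for each $s\in\Sigma$ the class $\alpha$ vanishes on a finite \'etale cover of $X_s$, then $\alpha$ is Azumaya.
\end{Teo}

We will dominate the given covers of the fibers by a finite flat cover of $X$. This requires two lemmas. The first is a projective form of the splitting algebra argument of \cite{Gab}.

\begin{Lemma}\label{lemma splitting}
Let $Y$ be projective, and let $(U,u)\to(Y,s)$ be an \'etale neighborhood of a closed point. There is a finite flat cover $Y_1\to Y$ such that every point $s_1$ over $s$ has a Zariski neighborhood with a $Y$-morphism to $U$ sending $s_1$ to $u$.
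\end{Lemma}

\begin{proof}
Let $L$ be ample on $Y$. After shrinking, $U$ is standard \'etale \cite[Tag 02GT]{Stacks}. So, replacing $L$ by a power, we may assume that $U$ is open in the zero scheme of a polynomial $t^d+a_1t^{d-1}+\dots+a_d$ over an affine open set $\{z\ne0\}$, with $z\in\oH^0(Y,L)$. Replacing $L$ and $z$ by further powers, each $z^ia_i$ extends to a section $\tilde a_i$ of $L^{i}$.

Let $t_1,\dots,t_d$ be the coordinates on the total space of $L^{\oplus d}$. Define $Y_1$ by requiring their $i$-th elementary symmetric function to be $(-1)^i\tilde a_i$ for all $i$. Then $Y_1\to Y$ is finite locally free of degree $d!$. At a point over $s$, one of the roots $t_j/z$ takes the value $t(u)$. This root defines the required morphism.
\end{proof}

\begin{Lemma}\label{lemma one point}
Let $Y$ be projective, and let $U$ be an affine neighborhood of a closed point $s$. Let a finite group $G$ act on a finite $U$-scheme $U'$. Assume that $U'/G=U$, and that $U'$ is a $G$-torsor over $U^\circ=U\smallsetminus\{s\}$. Then the stack $\cY$ obtained by gluing $[U'/G]$ and $Y\smallsetminus\{s\}$ along $U^\circ$ is a quotient stack.
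\end{Lemma}

\begin{proof}
The stack $\cY$ is a proper DM stack with coarse space $\pi\colon\cY\to Y$, and $\pi_*$ is exact on quasi-coherent sheaves. Let $G_s$ be the stabilizer over $s$. For a perfect complex $C$ on $\cY$, let $C(s)$ be its derived fiber over $s$. We call $C$ \emph{admissible} if every nontrivial irreducible representation of $G_s$ occurs in $\oH^0(C(s))$, and none occurs in $\oH^i(C(s))$ for $i\ne0$. It suffices to find an admissible vector bundle.

\underline{There is an admissible complex.} Let $V$ be the bundle on $[U'/G]$ given by the regular representation, and let $d=|G|$. Put $\eta=[V|_{U^\circ}]-d\in K_0(U^\circ)$. As $V\otimes V\cong V^{\oplus d}$, we have $\eta^2=-d\eta$. On the other hand $\eta$ is nilpotent, since it vanishes on the members of a finite open cover. Hence $m\eta=0$ for some $m\geq1$.

So the class of $V^{\oplus m}|_{U^\circ}$ extends to $K_0(Y\smallsetminus\{s\})$. A perfect complex on an open subscheme extends as soon as its class in $K_0$ does \cite[5.2.2]{TT}. Gluing such an extension to $V^{\oplus m}$ gives an admissible complex.

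\underline{Reducing the amplitude.} Let $C$ be admissible, with Tor-amplitude in $[a,b]$, where $a\le0<b$. The fiber of the top cohomology sheaf $\cH^b(C)$ over $s$ is $\oH^b(C(s))$, and $G_s$ acts trivially on it. By the exactness of $\pi_*$ and Nakayama's lemma, $\pi^*\pi_*\cH^b(C)\to\cH^b(C)$ is surjective.

Let $L$ be a sufficiently ample line bundle on $Y$. All the sheaves $\pi_*\cH^i(C)\otimes L$ are then globally generated and have no higher cohomology. The hypercohomology spectral sequence gives
\[
\oH^b(\cY,C\otimes\pi^*L)=\oH^0(Y,\pi_*\cH^b(C)\otimes L).
\]
Thus there is a morphism $(\pi^*L^{-1})^{\oplus r}[-b]\to C$ which is surjective on $\cH^b$. Its cone has Tor-amplitude in $[a,b-1]$. The cone is admissible, because $G_s$ acts trivially on the fiber of $\pi^*L$.

By iterating, we reach an admissible complex of amplitude in $[a,0]$. Its dual is admissible, of amplitude in $[0,-a]$. The same procedure now yields amplitude $[0,0]$, that is, a vector bundle.
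\end{proof}

\begin{proof}[Proof of Theorem~\ref{teo gabber}]
By Stein factorization we may assume that $f_*\cO_X=\cO_Y$. The fibers are then connected. So $\alpha|_{X_s}$ vanishes on a torsor under a finite group, which may depend on $s$. This torsor extends over the preimage of an \'etale neighborhood of $s$ \cite[Tag 0A48]{Stacks}.

A finite flat base change of $Y$ preserves our hypotheses, and it suffices to prove the theorem after one. We take the fiber product of the covers given by Lemma~\ref{lemma splitting} for the points of $\Sigma$. So we may assume that each torsor extends over the preimage of a Zariski neighborhood.

Fix $s\in\Sigma$. Let $U$ be an affine neighborhood with $U\cap\Sigma=\{s\}$, and let $X'_U\to X_U$ be the extended torsor, with group $G$. Put $U'=\spec\Gamma(X'_U,\cO)$. It is finite over $U$, it satisfies $U'/G=U$, and it agrees with $X'_U$ over $U\smallsetminus\{s\}$. Let $\cY$ be the stack of Lemma~\ref{lemma one point}. The equivariant map $X'_U\to U'$ lifts $f$ to a morphism $X\to\cY$, and $X'_U$ is the pull-back of the torsor $U'\to[U'/G]$.

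A separated DM quotient stack with quasi-projective coarse space has a finite flat cover by a scheme \cite[Theorem 2.1]{KV}. Let $Y^{(s)}\to\cY$ be such a cover. Then $X^{(s)}=X\times_\cY Y^{(s)}$ is a finite flat cover of $X$. On the fiber of $X^{(s)}$ over $s$, our torsor is pulled back from the fiber of $Y^{(s)}$, which is a finite $k$-scheme. So the torsor is trivial there, and $\alpha$ vanishes on this fiber.

Let $\widehat X$ be the fiber product over $X$ of all the $X^{(s)}$, and let $\widehat X\to\widehat Y\to Y$ be the Stein factorization. The scheme $\widehat Y$ is projective. The map $\widehat X\to\widehat Y$ is an isomorphism away from the finite preimage $\widehat\Sigma$ of $\Sigma$. Since $\alpha$ vanishes on $\widehat X_\Sigma$, its pull-back to $\widehat X$ lifts to
\[
\oH^2(\widehat X,\widehat X_\Sigma;\bmu_n)=\oH^2(\widehat Y,\widehat\Sigma;\bmu_n).
\]
It is therefore pulled back from $\widehat Y$, and it is Azumaya by Gabber's theorem. As $\widehat X\to X$ is a finite flat cover, $\alpha$ is Azumaya.
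\end{proof}

\section{From presentations to proper varieties}\label{sec construction}

In this section we construct realizations for which the converse of Theorem~\ref{teo obstruction} holds, and we deduce the results stated in the introduction. We fix a weighted presentation and keep Notation~\ref{notation Z}.

\subsection{Preliminaries on contractions}
Let $B$ be a connected closed subset of a proper scheme $W$. We say that a morphism from $W$ to a separated scheme \emph{isolates} $B$ if it is constant on $B$, and quasi-finite on $O\smallsetminus B$ for some open neighborhood $O$ of $B$.

For example, let $A_i$ be the product of the three factors of $A$ other than the $i$-th. Then $Z\to A_i$ isolates each marked line of direction $i$.

\begin{Lemma}\label{lemma contraction}
Let $B_1,\dots,B_t\subset W$ be pairwise disjoint connected closed subsets, each isolated by some morphism. There is a morphism $q\colon W\to X$ to a proper scheme, with $q_*\cO_W=\cO_X$, which contracts the $B_i$ to distinct points and is an isomorphism over the complement of these points.
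\end{Lemma}

\begin{proof}
The set $B_i$ is a connected component of a fiber of the morphism which isolates it. So it is a whole fiber of the Stein factorization $W\to W_i$, over a point $b_i$. Over a small punctured neighborhood of $b_i$ the map $W\to W_i$ is finite, hence an isomorphism. We glue small neighborhoods of the $b_i$ to $W\smallsetminus\bigcup B_i$. This gives a scheme $X$ of finite type and a proper surjection $q\colon W\to X$. Then $X$ is separated by \cite[Tag 09MQ]{Stacks}, and so it is proper.
\end{proof}

\begin{Remark}\label{remark collapse}
Let $\overline Z$ be the space obtained from $Z(\bC)$ by collapsing each marked line to a point. The marked lines are disjoint $2$-spheres. So every principal cover of $Z(\bC)$ descends to $\overline Z$. Moreover, with any coefficients, $\oH^2(\overline Z)\to\oH^2(Z)$ is injective, and its image consists of the classes vanishing on the marked lines.
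\end{Remark}

\subsection{Normal realizations}

\begin{Prop}\label{prop normal}
There is a realization $j\colon Z\to X$, with $X$ a normal proper variety, such that:
\begin{enumerate}
\item the marked lines are the only fibers of $j$ with more than one point;
\item there is a morphism from $X$ to a projective variety $Y$ which is an isomorphism over the complement of one point, and whose fiber over that point has support $j(Z)$;
\item there is $\beta\in\oH^2(X,\bZ)$ with $j^*\beta=\rho^*w$.
\end{enumerate}
One can choose $X$ of dimension five, or rational with isolated singularities.
\end{Prop}

\begin{proof}
\underline{Blowing up the centers.} Let $\widetilde A\to A$ be obtained by blowing up $\bP^N$ at the coordinate points of the centers. Let $b\colon\widetilde Z\to Z$ be the strict transform.

Near the point of the $i$-th center, $Z=T$ is the affine cone over the cycle of lines $B_i$ defined by the link of that center. There $\widetilde Z$ is the total space of $\cO_{B_i}(-1)$. The coordinate ring of the cone is $\bigoplus_{d\ge0}\oH^0(B_i,\cO(d))$: in degree $0$ because $B_i$ is connected, and in positive degree because the monomials supported on a vertex or an edge of the link form a basis of both sides. Hence $b_*\cO_{\widetilde Z}=\cO_Z$. Put $B=\bigcup B_i\subset\widetilde Z$.

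The star of a center is the cone over its link. Let $\widetilde K\to K$ be obtained by replacing each of these cones with the cylinder over the link. By the local description above, $\rho\circ b$ lifts to $\widetilde K$. Since $\widetilde K$ has a hole in each $2$-cell, it is homotopy equivalent to a graph. Therefore
\begin{equation}\label{eq dies}
b^*\rho^*w=0.
\end{equation}

\underline{An ambient variety.} Put $M=\widetilde A\times\bP^1$, and identify $\widetilde Z$ with $\widetilde Z\times\{0\}$. For each marked surface $R$, with strict transform $\widetilde R$, put $R'=\widetilde R\times\{t_R\}$. Here the $t_R\in\bP^1$ are distinct and nonzero. Let $Z^+\subset M$ be the disjoint union of $\widetilde Z$ and of the surfaces $R'$.

Choose a very ample line bundle $L$ on $M$ and a section $\theta\colon\cO_M\to L^{\oplus a}$ with zero scheme $Z^+$. Choose a surjection $\gamma\colon(L^{-1})^{\oplus a'}\to L^{\oplus a}$. Let $W_0\to M$ be the bundle of lines in the vector bundle
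\[
\cK=\ker\big((\theta,\gamma)\colon\cO_M\oplus(L^{-1})^{\oplus a'}\longrightarrow L^{\oplus a}\big).
\]
It is a smooth projective rational variety. The first summand $\cO_M$ lies in $\cK$ exactly over $Z^+$, and this embeds $Z^+$ in $W_0$.

The inclusion $L^{-1}\subset\oH^0(L)^\vee\otimes\cO_M$ defines a morphism $\psi$ from $W_0$ to the space of lines in $k\oplus(\oH^0(L)^\vee)^{\oplus a'}$. The fiber of $\psi$ over $[1:0]$ is $Z^+$. Away from $Z^+$ the map $\psi$ is injective, because a nonzero vector of $L^{-1}|_x\subset\oH^0(L)^\vee$ determines $x$.

The open subset of $W_0$ where the first coordinate is nonzero contains $Z^+$. It is a torsor over $M$ under the vector bundle $\ker\gamma$, so it is homotopy equivalent to $M$. Since $\widetilde R$ and $R'$ are homologous in $M$, they are homologous in $W_0$.

\underline{Lowering the dimension.} For the example with isolated singularities we put $W=W_0$. For the fivefold, let $d=\dim W_0$, and let $W\subset W_0$ be the intersection of $d-5$ general hypersurfaces of large degree containing $Z^+$.

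By Bertini's theorem, $W\smallsetminus Z^+$ is smooth of dimension five. As $\dim Z^+=3$, the scheme $W$ is a local complete intersection which is regular in codimension one. So it is normal.

The complement $W_0\smallsetminus W$ is a union of $d-5$ affine open sets of dimension $d$, so its cohomology vanishes in degrees $\ge2d-5$. By duality, $\oH_i(W_0,W)=0$ for $i\le5$. Thus $W$ is connected and $\oH_4(W)=\oH_4(W_0)$. In both cases, $W$ is a normal projective variety containing $Z^+$, in which $\widetilde R$ and $R'$ are homologous.

\underline{The contraction.} The following pairwise disjoint subsets of $W$ are isolated by morphisms:
\begin{itemize}
\item each surface $R'$, by $\psi$;
\item each cycle $B_i$, by the product of $\psi$ and $W\to A$;
\item each marked line of direction $i$ in $\widetilde Z$, by the product of $\psi$ and $W\to A_i$.
\end{itemize}
Let $B^+$ be their union, and let $q\colon W\to X$ be the contraction of Lemma~\ref{lemma contraction}. Then $X$ is a normal proper variety. If $W=W_0$, it is rational with isolated singularities.

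The map $q|_{\widetilde Z}$ is constant on the fibers of $b$, and $b_*\cO_{\widetilde Z}=\cO_Z$. So it factors through a morphism $j\colon Z\to X$, which satisfies (1). For a marked surface we have $j_*[R]=q_*[\widetilde R]=q_*[R']=0$. Hence $j$ is a realization.

Let $W\to Y$ be the Stein factorization of $\psi|_W$. Its positive-dimensional fibers are $\widetilde Z$ and the surfaces $R'$. It therefore factors through a morphism $X\to Y$ as in (2).

Finally, consider the commutative diagram, with integral coefficients,
\[
\begin{array}{ccccc}
\oH^1(B^+)&\longrightarrow&\oH^2(W,B^+)&=&\oH^2(X)\\
\downarrow&&\downarrow&&\phantom{j^*}\downarrow j^*\\
\oH^1(B)&\longrightarrow&\oH^2(\widetilde Z,B)&=&\oH^2(Z).
\end{array}
\]
By \eqref{eq dies}, the class $\rho^*w$ comes from $\oH^1(B)$. The left vertical arrow is surjective, since $B$ is a union of connected components of $B^+$. This proves (3).
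\end{proof}

\begin{Teo}\label{teo normal}
Let $X$ be as in Proposition~\ref{prop normal}, and let $\alpha\in\oH^2(X,\bmu_n)$ satisfy $j^*\alpha=\rho^*[w]_n$; for instance, $\alpha=\beta_n$. Then $\alpha$ is Azumaya if and only if the presentation is $n$-solvable.
\end{Teo}

\begin{proof}
One direction is Theorem~\ref{teo obstruction}, combined with \eqref{eq solvable}.

Conversely, suppose that the presentation is $n$-solvable. By Lemma~\ref{lemma malcev}, $[w]_n=\partial\tau$ for a finite principal cover $\tau$ of $K$. By Proposition~\ref{prop normal}(1), the space of complex points of $j(Z)$ is $\overline Z$. By Remark~\ref{remark collapse}, $\rho^*\tau$ descends to a cover $\overline\tau$ of $\overline Z$, and $\alpha|_{\overline Z}=\partial\overline\tau$. So $\alpha$ vanishes on a finite \'etale cover of the exceptional fiber of $X\to Y$, and Theorem~\ref{teo gabber} applies.
\end{proof}

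\subsection{Realizations of dimension three}
If $X$ is allowed to be reducible, the marked surfaces can be made homologous to zero by attaching cylinders.

\begin{Teo}\label{teo threefold}
There are a reduced proper scheme $X$ of dimension three and a class $\beta\in\oH^2(X,\bZ)$ such that, for every $n$, the class $\beta_n$ is Azumaya if and only if the presentation is $n$-solvable.
\end{Teo}

\begin{proof}
By Lemma~\ref{lemma contraction} we can contract the marked lines of $Z$. So we regard $\overline Z$ as a reduced proper scheme. Let $\mathbf R$ be the disjoint union of the marked surfaces, and let $\phi_0\colon\mathbf R\to Z$ be the natural map. Let $\phi_\infty\colon\mathbf R\to Z$ map each $\Pi_\sigma$ to itself by squaring the coordinates, and each $\Theta_\sigma$ onto $\Pi_\sigma$ by some finite morphism.

Together, these give a finite morphism $\mathbf R\times\{0,\infty\}\to\overline Z$. Let $X$ be the push-out of this morphism and of the inclusion $\mathbf R\times\{0,\infty\}\subset\mathbf R\times\bP^1$. It exists as a scheme, since finite subsets of $\mathbf R\times\bP^1$ lie in affine open sets; see \cite{Fer} or \cite[Tag 0E25]{Stacks}. It is reduced. It is proper of dimension three, as $\overline Z\sqcup(\mathbf R\times\bP^1)\to X$ is finite and surjective.

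In $\oH_4(X,\bQ)$ we have $[\Pi_\sigma]=4[\Pi_\sigma]$, and $[\Theta_\sigma]$ is a multiple of $[\Pi_\sigma]$. So $j\colon Z\to X$ is a realization.

The components of $\mathbf R$ are simply connected. Hence, with any coefficients, the Mayer--Vietoris sequence reads
\[
0\to\oH^2(X)\to\oH^2(\overline Z)\oplus\oH^2(\mathbf R\times\bP^1)\to\oH^2(\mathbf R\times\{0,\infty\}).
\]
A class pulled back from $K$ vanishes on the marked lines and surfaces. By Remark~\ref{remark collapse}, each $c\in\oH^2(K)$ therefore determines a unique class on $X$ which pulls back to $\rho^*c$ on $Z$ and to zero on $\mathbf R\times\bP^1$. Let $\beta$ be the class determined by $w$.

If $\beta_n$ is Azumaya, the presentation is $n$-solvable by Theorem~\ref{teo obstruction}. Conversely, if it is $n$-solvable, write $[w]_n=\partial\tau$ with $\tau$ finite. The cover $\rho^*\tau$ descends to $\overline Z$ and is trivial on $\mathbf R\times\{0,\infty\}$. So it extends to a principal cover of $X$ which is trivial on $\mathbf R\times\bP^1$. By uniqueness, the obstruction class of this cover is $\beta_n$. Thus $\beta_n$ vanishes on a finite \'etale cover of $X$, and it is Azumaya.
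\end{proof}

\subsection{Undecidability}
Theorems~\ref{teo normal} and~\ref{teo threefold} prove Theorem~\ref{teo universal}. Applying them to the presentation of Theorem~\ref{teo presentation} proves Theorem~\ref{teo main}.

In Corollary~\ref{cor main}, a stack is given to an algorithm as a smooth groupoid of affine schemes, described by polynomials over $\overline\bQ$. A class in $\Br'(X)$ is given by a $\bmu_n$-gerbe which represents it.

\begin{proof}[Proof of Corollary~\ref{cor main}]
Let $S$ be recursively enumerable and not recursive. Then no algorithm lists the primes outside $S$. Fix a presentation as in Theorem~\ref{teo presentation}, a five-dimensional realization $j\colon Z\to X$ as in Proposition~\ref{prop normal}, and an integral simplicial cocycle for $w$. This is a finite amount of data.

\underline{Problems (1) and (2).} Given $p$, the cocycle defines an explicit $\bmu_p$-gerbe on $Z$. Every $\bmu_p$-gerbe on $X$ is presented by an affine \'etale cover $U\to X$ and a central extension by $\bmu_p$ of the groupoid $U\times_XU\rightrightarrows U$. An isomorphism of gerbes is presented by an isomorphism of extensions over a common refinement. All these data consist of finitely many polynomials, and their validity can be tested with Gr\"obner bases.

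We enumerate them until we find a gerbe $\cX$ on $X$, together with an isomorphism between $j^*\cX$ and the explicit gerbe on $Z$. The search ends, because $\beta_p$ defines such a gerbe. By Theorem~\ref{teo normal}, the class of $\cX$ is Azumaya if and only if $p\in S$. As $\cX$ is a normal proper DM stack of dimension five, listing the negative instances of (1) or (2) would list the primes outside $S$.

\underline{Problem (3).} We attach to $\cX$ a point with stabilizer $G=\PGL_2$. Let $V=\Sym^2\oplus\Sym^{2p}$ be the space of pairs of binary forms of degrees $2$ and $2p$, and let $v=(xy,x^{2p}+y^{2p})$. The orbit of $v$ is closed, and its stabilizer is $\bmu_p$. Let $Q\subset\bA^1\times V$ be the closure of $\{(t,t\,gv):t\ne0,\ g\in G\}$.

A homogeneous invariant of $V$ restricts on $Q$ to a multiple of a power of $t$. So $[Q/G]\to\bA^1$ is a good moduli space. The section $t\mapsto(t,tv)$ gives a morphism $\bA^1\times\cB\bmu_p\to[Q/G]$. It is an isomorphism over $t\ne0$, and it sends $t=0$ to a point with stabilizer $G$.

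Let $X'$ be the union of $X$ and $\bP^1$, with a point of $X$ identified with $1\in\bP^1$. Pull $\cX$ back to $X'\smallsetminus\{0\}$ along the retraction onto $X$. Glue the result to $[Q/G]|_{\bA^1\smallsetminus\{1\}}$ along the trivial gerbe over $\bP^1\smallsetminus\{0,1,\infty\}$. We obtain a stack $\cX'$ with affine diagonal and proper good moduli space $X'$, and we can compute a presentation of it from $p$.

Suppose that $\cX'$ is the quotient of a DM stack by some $\GL_N$. Then it has a vector bundle on which all stabilizers act with finite kernel. As $G$ has no nontrivial finite normal subgroup, it acts faithfully at the origin. The weights of $\bmu_p$ are locally constant along the section above and along the gerbe. So $\bmu_p$ acts faithfully over $X$. Hence $\cX$ is a quotient stack and $p\in S$.

Conversely, let $p\in S$, and let $E$ be a twisted bundle of rank $r$ on $\cX$. The weights of $\bmu_p$ on the adjoint representation $\mathfrak g$ of $G$ are $1,-1,0$. So the pull-back of $E\oplus E^\vee\oplus\cO^{\oplus r}$ and the bundle defined by $\mathfrak g^{\oplus r}$ are isomorphic over $\bP^1\smallsetminus\{0,1,\infty\}$. They glue to a vector bundle on $\cX'$ on which all stabilizers act faithfully, and $\cX'$ is a quotient stack. Thus $\cX'$ is a negative instance of (3) exactly when $p\notin S$.
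\end{proof}

\begin{Remark}
Theorem~\ref{teo obstruction} was proved over $\bC$, so Theorems~\ref{teo main} and~\ref{teo universal} remain true after base change to $\bC$. Singularities are essential to our argument, and it says nothing about smooth stacks, which are the setting of \cite{DLI}. We do not know whether being a quotient stack is decidable for smooth Artin stacks with affine diagonal, nor whether Theorem~\ref{teo main} holds for normal varieties of dimension three or four.
\end{Remark}

\end{document}
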